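\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry,amssymb,amsmath,enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title[Isotopy classes of expanders]{On the isotopy classes of self expanders of the mean curvature flow in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a properly embedded surface in $\R^3$, of finite or infinite topological type, is isotopic to a self expander exactly when it is isotopic to a surface on which $|X|^2$ is a Morse function without local maxima. The expander can be taken to be stable. As consequences, knotted asymptotically conical expanders of genus $g$ with $r$ ends exist exactly when $r\geq2$ and $(g,r)\neq(0,2)$, the least number of ends of an expanding torus around a knot is the bridge number of the knot, and every open orientable surface embeds as a stable expander.
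\end{abstract}
\maketitle

\section{Introduction}

A surface can move by mean curvature flow through dilations of itself in two ways.
\begin{itemize}
\item It is a \textbf{self shrinker} if $\sqrt{-t}\,M$, $t<0$, solves the flow. Shrinkers describe how singularities form.
\item It is a \textbf{self expander} if $\sqrt{t}\,M$, $t>0$, solves the flow, that is, if $\vec H=\frac12X^\perp$. Expanders describe how the flow can leave a conical singularity.
\end{itemize}
Both are minimal surfaces, for the metrics $e^{-|X|^2/4}g_{\mathrm{Euc}}$ and $e^{|X|^2/4}g_{\mathrm{Euc}}$ respectively. The first metric resembles the round sphere, and the second resembles hyperbolic space.

The resemblance extends to knotting. Lawson \cite{Law} proved that embedded minimal surfaces in $S^3$ are unknotted, and Mramor and Wang \cite{MW1} proved the same for closed shrinkers. In $\mathbb H^3$, de Oliveira and Soret \cite{dOS} found knotted minimal surfaces. Recently Mramor and Wang \cite{MW2} carried their construction over to expanders. For each $g\geq1$ and all sufficiently large $r$ they obtain knotted expanders of genus $g$ with $r$ ends, among them a trefoil with three ends. They also prove that asymptotically conical expanders which are annuli or have one end are unknotted. This leaves open how many ends knotting requires and, more generally, which isotopy classes contain an expander. We answer both questions.

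Call a properly embedded surface in $\R^3$ \textbf{ribbon} if it is ambiently isotopic to a surface on which $|X|^2$ is a Morse function with no local maxima. Call it \textbf{finitely ribbon} if the number of critical points can also be taken to be finite.

\begin{thm}\label{main}
A properly embedded surface $S\subset\R^3$, possibly disconnected or of infinite topological type, is isotopic to a properly embedded expander if and only if it is ribbon. It is isotopic to a smoothly asymptotically conical expander if and only if it is finitely ribbon. In both cases the expander can be chosen to be stable.
\end{thm}

The necessity is the observation of \cite[Section 4]{MW2}, which goes back to Meeks \cite{Me}. What is new is that there is no other obstruction. For comparison, the isotopy classes of minimal surfaces in Euclidean $\R^3$, which are far more restricted, were classified by Frohman and Meeks \cite{FM}.

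As in \cite{MW2}, a connected asymptotically conical surface is \emph{knotted} if, in large balls, it is not isotopic to a standard closed surface with straight, possibly nested, half-cylinders attached. Given a knot $K$, we call such a surface a \emph{$K$-torus with $r$ ends} if its intersection with each large ball, together with $r$ disjoint discs in the boundary sphere, bounds a tubular neighborhood of a knot of type $K$. We write $b(K)$ for the bridge number.

\begin{thm}\label{sharp}
Consider connected, properly embedded, smoothly asymptotically conical expanders in $\R^3$.
\begin{enumerate}
\item There is a knotted one of genus $g$ with $r$ ends if and only if $r\geq2$ and $(g,r)\neq(0,2)$. For each such pair there are infinitely many pairwise non-isotopic stable knotted ones.
\item For any knot $K$, there is one which is a $K$-torus with $r$ ends if and only if $r\geq b(K)$.
\end{enumerate}
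\end{thm}

So the trefoil needs exactly two ends, and knotting already occurs in genus zero. The ``only if'' in (1) is \cite[Theorem 1.2]{MW2}. It is noted in \cite{MW2}, with reference to \cite{dOS}, that the number of ends in their construction can be expressed through a bridge number. Part (2) identifies the exact minimum over all expanders.

Expanders of positive finite genus were also constructed by Shao and Zou \cite{SZ} and by Hoffman, Mart\'in and White \cite{HMW}. Theorem \ref{main} removes all restrictions on the topological type, allowing for instance infinite genus or a Cantor set of ends.

\begin{cor}\label{all}
Every open, connected, orientable surface can be properly embedded in $\R^3$ as a stable expander.
\end{cor}

The corresponding statement in $\mathbb H^3$ is a theorem of Mart\'in and White \cite{MaW}. Their surfaces are moreover area minimizing, which we do not claim for ours.

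Our proof combines two known strategies. From \cite{dOS,MW2} we take the use of catenoid-like barriers to make a surface incompressible, so that area can be minimized in its isotopy class. From \cite{MaW} we take the idea of reaching infinite topology by adding thin bands at infinity, one at a time. We build explicit barriers (Section 2) and use them to show that a thin band leaves no trace in a fixed ball (Section 3). We then place barriers under each saddle of $|X|^2$ and show that they determine the isotopy class (Section 4). The consequences are derived in Section 5.

\section{Construction of solid tubes as barriers}

The barriers of this section play the role of the expanding annuli of \cite{MW2}. As there, they consist of two convex pieces with flattened sides, joined by a small neck. Here all three pieces are given by formulas. We will:
\begin{enumerate}
\item round off the cone over a spherical triangle, obtaining a barrier exponentially close to the faces of the cone;
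\item join two such barriers by a piece of a hyperboloid.
\end{enumerate}

We write $B_R$ for the closed ball of radius $R$ about the origin. For $A\subset S^2$ and $J\subset(0,\infty)$ we put $A\times J=\{r\theta:\theta\in A,\ r\in J\}$ and $C(A)=A\times(0,\infty)$. An \emph{expander in $B_\rho$} is a compact embedded expander $E\subset B_\rho$ with $\partial E=E\cap\partial B_\rho$. Stability refers to the expander metric $e^{|X|^2/4}g_{\mathrm{Euc}}$, while lengths and areas, written $|\cdot|$, are Euclidean.

On an expander $E$, the operator $\LL=\Delta_E+\frac12\langle X,\nabla^E\cdot\,\rangle$ satisfies
\[
\LL F=\tr_{TE}\nabla^2F+\tfrac12\langle X,\nabla F\rangle
\]
for functions $F$ on $\R^3$. Thus $\LL|X|^2>0$, and $\LL\ell=\ell/2$ for linear $\ell$. So there are no closed expanders, and a compact expander whose boundary lies in a plane through the origin lies in that plane.

We say that $\{F\geq0\}$ is a \emph{barrier} at a point of $\{F=0\}$ if $\nabla F\neq0$ there and
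\begin{equation}\label{barrier}
\tr_{(\nabla F)^\perp}\nabla^2F+\tfrac12\langle X,\nabla F\rangle>0 .
\end{equation}
This says that the complement is strictly mean convex in the expander metric. In particular, no expander can touch the set there from outside at an interior point.

Let $T\subset S^2$ be a closed convex geodesic triangle. Its cone is cut out by three inequalities $\ell_i=\langle n_i,X\rangle\geq0$, with $n_1,n_2,n_3$ independent unit vectors. Define
\[
\Omega(T)=\{e^{-\ell_1/4}+e^{-\ell_2/4}+e^{-\ell_3/4}\leq1\}.
\]

\begin{lem}\label{body}
\begin{enumerate}[label=\alph*)]
\item $\Omega(T)$ is convex, lies in $C(\Int T)$, is mapped into itself by dilations with factor $s\geq1$, and has distance at least $1/\diam T$ from the origin.
\item Given $c>0$, the interior of $\Omega(T)$ contains every sufficiently large $X$ with $\ell_1\geq|X|^{-2}$ and $\ell_2,\ell_3\geq c|X|$.
\item $\Omega(T)$ is a barrier at every boundary point, and it is disjoint from every compact expander whose boundary misses $C(T)$.
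\end{enumerate}
\end{lem}

\begin{proof}
For the distance bound in (a), note that at a point of $\Omega(T)$ some $\ell_i\geq4\log3>1$, while $\ell_i\leq|X|\diam T$ on $C(T)$. The rest of (a) is immediate. Part (b) follows from $e^{-|X|^{-2}/4}\leq1-|X|^{-2}/8$ for large $X$.

For (c), let $0<\lambda\leq\frac14$, $p_i=e^{-\lambda\ell_i}$ and $F=1-\sum p_i$. On $\{F=0\}$ the $p_i$ sum to one, and
\[
\nabla F=\lambda\bar n,\qquad \bar n=\sum p_in_i\neq0,\qquad\nabla^2F=-\lambda^2\sum p_i\,n_i\otimes n_i .
\]
The component of $n_i$ orthogonal to $\bar n$ has squared length at most
\[
|n_i-\bar n|^2\leq4(1-p_i)^2\leq4\log(1/p_i).
\]
Also $\langle X,\nabla F\rangle=\sum p_i\log(1/p_i)$. So the left side of \eqref{barrier} is at least
\[
\big(\tfrac12-4\lambda^2\big)\sum p_i\log(1/p_i)>0 .
\]
Hence all the dilates $s\Omega(T)$, $s\geq1$, are barriers. They lie in $C(T)$ and leave every compact set as $s\to\infty$. If a compact expander as in (c) met $\Omega(T)$, it would touch the last dilate that it meets from outside at an interior point, which is impossible.
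\end{proof}

Covering by small triangles gives the following.

\begin{cor}\label{confine}
If $A,A'\subset S^2$ are disjoint compact sets, there is $r_0$ such that every compact expander with boundary in $C(A)$ misses $A'\times[r_0,\infty)$.
\end{cor}

Next let $\Pi=\{x=0\}$ be a plane through the origin, and write $X=(x,X')$ with $X'\in\Pi$. For $P\in\Pi$ with $|P|\geq1$, put $\delta=1/(10|P|)$ and define the \emph{neck}
\[
N_P=\{G\geq0,\ |x|\leq\delta/5\},\qquad G=\delta^2+2x^2-|X'-P|^2 .
\]
Its boundary consists of two closed discs in the planes $x=\pm\delta/5$, the \emph{lids}, and a \emph{side} in $\{G=0\}$.

\begin{lem}\label{neck}
$N_P$ is a barrier along its side, where its unit normal $\nu$ satisfies $\nu_x^2\leq4/25$.
\end{lem}

\begin{proof}
On the side, $|\nabla G|^2=4\delta^2+24x^2\in[4\delta^2,5\delta^2]$, so $\nu_x^2\leq16x^2/(4\delta^2)\leq4/25$. Since $\nabla^2G=\mathrm{diag}(4,-2,-2)$, the trace in \eqref{barrier} is $2-6\nu_x^2>1$. The other term has size at most $\frac12\cdot2|P|\cdot3\delta<1$.
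\end{proof}

Now let $e\subset S^2\cap\Pi$ be a geodesic segment with midpoint $\theta_0$. Take small triangles $T_\pm$ on the two sides of $\Pi$ whose common side is a subarc of $e$ centered at $\theta_0$. By Lemma \ref{body}(b), if $P$ is a large enough multiple of $\theta_0$, then
\begin{equation}\label{lids}
\text{for all $s\geq1$ the lids of $N_{sP}$ lie in $\Int\Omega(T_+)\cup\Int\Omega(T_-)$.}
\end{equation}
Choose triangles $T'_\pm\subset\Int T_\pm$ so close to $T_\pm$ that the lids of $N_P$ still lie in the interiors of $\Omega(T'_\pm)$. We call
\[
\Omega(T'_+)\cup N_P\cup\Omega(T'_-)
\]
a \textbf{tube across $e$}, and we call $T'_\pm$ its \emph{feet}. The feet are disjoint from $\Pi$, so a thin enough band along $e$ passes between them. By Lemma \ref{body}(a), the tube can be placed outside any given ball and inside the cone over any given neighborhood of $\theta_0$.

Let $\beta^0\subset S^2$ be the short geodesic segment, perpendicular to $e$ at $\theta_0$, for which $|P|\beta^0$ runs from one lid of $N_P$ to the other. The curve
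\[
\big(\beta^0\times\{|P|\}\big)\cup\big(\partial\beta^0\times[|P|,\infty)\big)
\]
lies in the interior of the tube. We call it the \emph{core}.

We always take $|P|$ large and $T'_\pm$ very close to $T_\pm$. Near $N_P$ two of the three weights $p_i$ are then small, so the normals of $\partial\Omega(T'_\pm)$ are nearly perpendicular to $\Pi$. By Lemma \ref{neck} these surfaces cross the side of $N_P$ transversally. They are also transverse to every sphere $\partial B_\rho$ enclosing $N_P$. Indeed $\langle X,\nabla F\rangle>0$, so by convexity a tangency can only occur at the point nearest the origin.

We use the following classical existence theorem.

\begin{thm}[Meeks--Yau \cite{MY}, Hass--Scott {\cite[Section 6]{HS}}]\label{plateau}
Let $W$ be a compact, orientable, irreducible Riemannian $3$-manifold whose boundary is piecewise smooth and mean convex, with interior dihedral angles less than $\pi$. Let $\Sigma\subset W$ be a compact, connected, orientable, properly embedded, $\pi_1$-injective surface, whose boundary is nonempty and lies in a smooth, strictly mean convex part of $\partial W$. Then $\Sigma$ is isotopic rel boundary to a smooth embedded surface of least area in its class, which is therefore minimal and stable.
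\end{thm}

The existence of a stable minimal surface isotopic to $\Sigma$ extends to disconnected $\Sigma$ whose components satisfy these hypotheses. Isotope one component to a minimal surface, cut $W$ along it, and repeat. The maximum principle keeps the components disjoint.

The theorem applies, in the expander metric, to the closure $W$ of the complement in $B_\rho$ of finitely many disjoint tubes with necks in $\Int B_\rho$. The conditions on $\partial W$ were checked above. Moreover $W$ is irreducible, because each tube meets $B_\rho$ in a connected set which reaches $\partial B_\rho$.

\section{Attaching thin bands at infinity}

A \emph{link} is a finite, possibly empty, union $\Gamma$ of disjoint smooth simple closed curves in $S^2$. A \emph{move} on $\Gamma$ is one of the following:
\begin{itemize}
\item a point $\alpha\in S^2\setminus\Gamma$ (a \emph{birth});
\item an embedded arc $\alpha$, made of finitely many geodesic \emph{edges}, which meets $\Gamma$ transversally at its endpoints and nowhere else (a \emph{band move}).
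\end{itemize}
Let $Q^\eps$ be the disc of radius $\eps$ about the point, or the band of width $2\eps$ along the arc with its two ends on $\Gamma$. Let $\Gamma^\eps$ be the mod $2$ sum $\Gamma+\partial Q^\eps$ with its corners rounded. As $\eps_i\to0$, the links $\gamma_i=\Gamma^{\eps_i}$ satisfy
\begin{equation}\label{conv}
\begin{gathered}
\gamma_i\to\Gamma\ \text{ in $C^1$, with multiplicity one, on compact subsets of }S^2\setminus\alpha,\\
\HH^1\llcorner\gamma_i\to\HH^1\llcorner\Gamma+2\,\HH^1\llcorner\alpha .
\end{gathered}
\end{equation}
When we speak of \emph{tubes across $\alpha$}, we mean one tube across each edge, with the interiors of the triangles $T_\pm$ disjoint from $\Gamma\cup\alpha$. A birth has no tubes.

The goal of this section is to show that the doubled arc in \eqref{conv} is invisible to expanders which avoid these tubes. We begin with the monotonicity of area ratios (see for instance \cite[Section 2]{HMW}) and a localized form of it.

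\begin{lem}\label{mono}
Let $E$ be an expander in $B_\rho$ with $\partial E=\rho\gamma$. Then $r^{-2}|E\cap B_r|$ is nondecreasing on $(0,\rho]$ and is at most $|\gamma|/2$. If $\psi\in C^1(S^2)$ is extended homogeneously of degree zero, then
\[
\frac1{r^2}\int_{E\cap B_r}\psi^2\leq\frac12\int_\gamma\psi^2+\frac{c(\psi)\,|\gamma|}{r}\qquad(0<r\leq\rho).
\]
\end{lem}

\begin{proof}
Let $Y=\psi^2X$. Since $\langle\nabla\psi,X\rangle=0$,
\[
\Div_EY+\langle\vec H,Y\rangle=2\psi^2+\tfrac12\psi^2|X^\perp|^2-2\psi\langle\nabla\psi,X^\perp\rangle .
\]
The sum of the last two terms is at least $-2|\psi||\nabla\psi||X|$, and also at least $-2|\nabla\psi|^2$. As $|\nabla\psi|=O(1/|X|)$, it is at least $-c/|X|$, where $c=0$ if $\psi$ is constant. Put $m(r)=\int_{E\cap B_r}\psi^2$. The divergence theorem and the coarea formula give
\[
2m(r)-c\int_{E\cap B_r}|X|^{-1}\leq\int_{E\cap\partial B_r}\psi^2|X^T|\leq r\,m'(r)
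\]
for almost every $r$. At $r=\rho$ the first inequality also holds, and the middle term is at most $\rho^2\int_\gamma\psi^2$.

Taking $\psi=1$ proves the first assertion, which implies $\int_{E\cap B_r}|X|^{-1}\leq|\gamma|r$. For general $\psi$ we obtain
\[
\Big(\frac m{r^2}\Big)'\geq-\frac{c|\gamma|}{r^2},\qquad\frac{m(\rho)}{\rho^2}\leq\frac12\int_\gamma\psi^2+\frac{c|\gamma|}{2\rho}.
\]
Now integrate from $r$ to $\rho$.
\end{proof}

Regularity at infinity is supplied by a result of Bernstein and Wang.

\begin{thm}[{\cite[Proposition 3.3]{BW}}]\label{BW}
For each link $\Gamma$ there are constants $\mathcal R$ and $\Lambda$ with the following property. Suppose $M$ is a properly embedded expander and $\HH^2\llcorner(sM)\to\HH^2\llcorner C(\Gamma)$ as $s\to0$. Then $M$ is smoothly asymptotic to $C(\Gamma)$, and outside $B_{2\mathcal R}$ it is the normal graph over the cone of a function $f$ with $|f|+|\nabla f|\leq\Lambda/|X|$.
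\end{thm}

\begin{prop}\label{compact}
Let $\Gamma$ be a link, let $\alpha$ be a move or the empty set, and fix tubes across $\alpha$. Let $E_i$ be stable expanders in $B_{\rho_i}$, with $\rho_i\to\infty$, which miss the interiors of the tubes. Suppose $\partial E_i=\rho_i\gamma_i$, where the $\gamma_i$ satisfy \eqref{conv}. Then a subsequence converges smoothly, with multiplicity one, to a stable expander which is smoothly asymptotic to $C(\Gamma)$.
\end{prop}

\begin{proof}
Lemma \ref{mono} gives local area bounds, and Schoen's estimate for stable minimal surfaces \cite{Sch} gives local curvature bounds. So a subsequence converges smoothly, with finite multiplicities, to a properly embedded stable expander $M$. Let $\mu$ be the limit of the area measures. By Lemma \ref{body}(c), applied to slightly smaller triangles,
\begin{equation}\label{miss}
M\cap\Int\Omega(T)=\emptyset\quad\text{whenever }\Int T\text{ misses }\Gamma\cup\alpha .
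\end{equation}

\emph{Step 1: $M$ does not go to infinity along the edges.} Let $e\subset\Pi=\{x=0\}$ be an edge, and let $N_{P_0}$ be the neck of its tube. Call $P\in C(e)$ \emph{good} if $|P|\geq1$ and the lids of $N_P$ miss $M$. If $P$ is good and $M$ misses $\Int N_P$, then $M$ misses $N_P$ by Lemma \ref{neck}. So the condition $M\cap N_P=\emptyset$ is both open and closed among good points. By \eqref{lids} and \eqref{miss}, all the points $sP_0$ with $s\geq1$ are good. The condition holds at $P_0$, because $M$ misses the interior of the tube.

Let $e'$ be a compact subarc of the interior of $e$ which contains the midpoint. Choose two triangles, one on each side of $\Pi$, whose interiors miss $\Gamma\cup\alpha$ and whose common side contains $e'$ in its interior. By \eqref{miss} and Lemma \ref{body}(b), every sufficiently large $X\in M$ in a conical neighborhood of $C(e')$ satisfies $|x|<|X|^{-2}$. The lids of $N_P$ have $|x|=1/(50|P|)$, so all large $P\in C(e')$ are good. These points are joined to $P_0$ through good points, and hence $M\cap N_P=\emptyset$ for all of them.

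But a large point $X$ with $|x|<|X|^{-2}$ lies in $N_{X'}$. So each interior point of $e'$ has a neighborhood whose cone meets $M$ in a bounded set. By \eqref{miss} the same holds for each point outside $\Gamma\cup\alpha$. Thus, if $\mathcal V$ is the finite set of vertices of $\alpha$ (the point itself for a birth),
\begin{equation}\label{bdd}
M\cap C(A)\text{ is bounded for every compact }A\subset S^2\setminus(\Gamma\cup\mathcal V).
\end{equation}

\emph{Step 2: upper area bound.} Given $\sigma>0$, choose $0\leq\psi\leq1$ with $\psi=1$ near $\Gamma\cup\mathcal V$ and $\int_\alpha\psi^2\,d\HH^1\leq\sigma$. By \eqref{conv}, \eqref{bdd} and Lemma \ref{mono},
\[
\mu(B_r)\leq\int_{B_r}\psi^2\,d\mu+O(1)\leq\big(\tfrac12|\Gamma|+\sigma\big)r^2+O(r).
\]
Hence $\limsup_{r\to\infty}r^{-2}\mu(B_r)\leq|\Gamma|/2=|C(\Gamma)\cap B_1|$.

\emph{Step 3: lower area bound.} Let $M'$ be the union of the components of $M$ of odd multiplicity. Fix a compact set $\Gamma'\subset\Gamma\setminus\alpha$ and a small $t>0$. For $\theta\in\Gamma'$, let $\kappa_\theta\subset S^2$ be the geodesic of length $2t$ normal to $\Gamma$ and centered at $\theta$. For large $i$, it crosses $\gamma_i$ exactly once. By Corollary \ref{confine} there is $r_0$, independent of $\theta$ and of large $i$, such that $\partial\kappa_\theta\times[r_0,\infty)$ misses $E_i$ and $M$.

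Fix $r\geq r_0$. Sliding $r\kappa_\theta$ out to $\partial B_{\rho_i}$ shows that it has odd intersection number with $E_i$. It must therefore meet $M'$. The projection which collapses each $r\kappa_\theta$ to $r\theta$ thus maps a part of $M'$ onto $\Gamma'\times[r_0,\infty)$, and it multiplies areas by at most $1+O(t)$. Letting $t\to0$ and enlarging $\Gamma'$, we find
\[
\liminf_{s\to0}|sM'\cap O|\geq|C(\Gamma)\cap O|\quad\text{for every open set }O .
\]

Together with Step 2, this gives $\HH^2\llcorner(sM')\to\HH^2\llcorner C(\Gamma)$. It also shows that the nonnegative measure $\mu-\HH^2\llcorner M'$ has mass $o(r^2)$ in $B_r$. By monotonicity, every component of $M$ has at least quadratic area growth. Hence $M=M'$ and the multiplicity is one. Theorem \ref{BW} completes the proof.
\end{proof}

We restate this in the form needed for induction. Let $n$ be a unit normal of $\Gamma$ in $S^2$, and let $\eta>0$ be less than the normal injectivity radius of $\Gamma$. A link is \emph{$\eta$-close} to $\Gamma$ if it is a graph $\{\exp_\theta(u(\theta)n):\theta\in\Gamma\}$ with $|u|+|u'|\leq\eta$. A surface is \emph{$\eta$-conical over $\Gamma$ on an interval $J$} if its intersection with $S^2\times J$ is
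\[
\{r\exp_\theta(u(\theta,r)n):\theta\in\Gamma,\ r\in J\},\qquad|u|+|\partial_\theta u|+r|\partial_ru|\leq\eta .
\]
It is \emph{$\eta$-conical over $\Gamma$ at radius $R$} if this holds for $J=[R/2,2R]$. By Theorem \ref{BW} there is $R^*(\Gamma,\eta)$ such that every expander smoothly asymptotic to $C(\Gamma)$ is $\frac\eta2$-conical over $\Gamma$ on $[R^*/3,\infty)$.

\begin{cor}\label{bridge}
Fix $\Gamma$, $\eta$, a radius $R\geq R^*(\Gamma,\eta)$, a move $\alpha$, and tubes across $\alpha$. For every sufficiently small $\eps$ there are $\eta'>0$ and $R'>2R$ with the following property. Suppose $E$ is a stable expander in $B_\rho$, with $\rho\geq R'$, which misses the interiors of the tubes, and suppose $\rho^{-1}\partial E$ is $\eta'$-close to $\Gamma^\eps$. Then $E$ is $\eta$-conical over $\Gamma$ at radius $R$.
\end{cor}

\begin{proof}
Put $R'=2R+1/\eps$. Choose $\eta'(\eps)$ so small that, whenever $\eps_i\to0$, any links $\eta'(\eps_i)$-close to $\Gamma^{\eps_i}$ satisfy \eqref{conv}. Suppose there were counterexamples $E_i$ with $\eps_i\to0$. By Proposition \ref{compact}, a subsequence converges smoothly and with multiplicity one to a surface which is $\frac\eta2$-conical over $\Gamma$ on $[R/3,\infty)$. Then $E_i$ is $\eta$-conical at radius $R$ for large $i$, a contradiction.
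\end{proof}

\section{Producing expanders in a given isotopy class}

We now prove Theorem \ref{main}. For the necessity we repeat the argument of \cite{MW2}. If $M$ is a properly embedded expander, then $f_a=|X-a|^2$ is Morse on $M$ for almost every $a$, and
\[
\Delta_Mf_a=4+|X^\perp|^2-\langle a,X^\perp\rangle\geq4-|a|^2/4 .
\]
So $f_a$ has no local maxima when $|a|<4$, and translating by $-a$ shows that $M$ is ribbon. If $M$ is asymptotically conical, the critical points of $f_a$ lie in a compact set and so are finite in number.

Conversely, suppose $|X|^2$ is Morse on $S$ with no local maxima. After a small perturbation, $0\notin S$ and the critical values are distinct. Choose regular radii $r_0<r_1<\cdots$ such that $S\cap B_{r_0}=\emptyset$ and exactly one critical point lies between consecutive radii. The sequence either is finite and encloses all the critical points, or tends to infinity.

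The \emph{trace} of a move on $\Gamma$ in a shell $S^2\times[a,b]$ is the surface
\[
\big(\Gamma\times[a,s]\big)\cup\big(Q^\eps\times\{s\}\big)\cup\big(\Gamma^\eps\times[s,b]\big),\qquad a<s<b,
\]
with its corners rounded. By Morse theory, the part of $S$ between $r_j$ and $r_{j+1}$ is the trace of a birth (index $0$) or of a band move (index $1$), up to a diffeomorphism of the shell fixing the inner sphere. Up to such diffeomorphisms, a trace depends only on the class of $\alpha$ under isotopies of $S^2$ preserving $\Gamma$.

\subsection*{The model surface} We construct inductively a surface $\Sigma$ isotopic to $S$, together with a family of tubes. At the start of step $j$ we have:
\begin{itemize}
\item a link $\Gamma_j$ and numbers $\eta_j$, $R'_j$;
\item finitely many disjoint tubes with necks in $\Int B_{R_j'}$, whose feet are pairwise disjoint and disjoint from $\Gamma_j$;
\item the surface $\Sigma\cap B_{R'_j}$, with boundary $R_j'\Gamma_j$, and an orientation preserving diffeomorphism $\Phi_j:(B_{r_j},S\cap B_{r_j})\to(B_{R'_j},\Sigma\cap B_{R'_j})$.
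\end{itemize}
We start with $\Gamma_0=\emptyset$, $\eta_0=R_0'=1$ and no tubes. Step $j$ consists of the following choices, made in this order.

\begin{enumerate}
\item The map $\Phi_j$ carries the next move of $S$ to an isotopy class of moves on $\Gamma_j$. The existing feet are disjoint discs in $S^2\setminus\Gamma_j$, so we can choose a representative $\alpha_j$ which misses them.

\item Choose a thin closed regular neighborhood $U_j$ of $\Gamma_j\cup\alpha_j$ which misses the existing feet. For each edge of $\alpha_j$, let $\beta$ be the geodesic segment which crosses $U_j$ perpendicularly at the midpoint of the edge. These \emph{cross-cuts} divide $U_j$ into discs and annuli, with one annulus for each component of $\Gamma_j$. Fix a compact neighborhood $U^-_j\subset\Int U_j$ of $\Gamma_j\cup\alpha_j$. Decrease $\eta_j$ so that the closed $\eta_j$-neighborhood of $\Gamma_j$ lies in $U_j^-$ and misses the cross-cuts.

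\item Choose $R_j\geq\max\{R'_j,R^*(\Gamma_j,\eta_j)\}$ so large that every compact expander with boundary in $C(U_j^-)$ lies, outside $\Int B_{R_j}$, in $C(\Int U_j)$. This is possible by Corollary \ref{confine}.

\item Choose disjoint tubes across $\alpha_j$ which lie in $C(\Int U_j\setminus\Gamma_j)$ and outside $B_{R_j}$. Each segment $\beta^0$ then lies in the interior of a cross-cut $\beta$. Choose $s_j>2R_j$ so that the new necks lie in $\Int B_{s_j}$.

\item Apply Corollary \ref{bridge} to $\Gamma_j$, $\eta_j$, $R_j$, $\alpha_j$ and the new tubes. Take $\eps$ so small that $Q^\eps$ and $\Gamma_{j+1}:=\Gamma_j^\eps$ lie in $\Int U_j^-$ and miss all the feet. Let $\eta_{j+1}\leq\eta'$ and $R'_{j+1}>\max\{R',2s_j\}$. We take $\eta_{j+1}$ so small that each link $\eta_{j+1}$-close to $\Gamma_{j+1}$ lies in $U_j^-$ and meets each cross-cut $\beta$ transversally in exactly two points, both interior to $\beta^0$.

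\item Between the radii $R'_j$ and $R'_{j+1}$, let $\Sigma$ be the trace of $\alpha_j$ with $Q^\eps$ placed at radius $s_j$. Extend $\Phi_j$ to $\Phi_{j+1}$.
\end{enumerate}

If $S$ has only $n$ critical points, we stop after step $n-1$. We then choose $R_n\geq\max\{R_n',R^*(\Gamma_n,\eta_n)\}$ and continue $\Sigma$ as the cone over $\Gamma_n$. In either case the maps $\Phi_j$ yield an orientation preserving diffeomorphism of $\R^3$ taking $S$ to $\Sigma$. Such a diffeomorphism is isotopic to the identity, so it suffices to find an expander isotopic to $\Sigma$.

By construction the tubes are pairwise disjoint and miss $\Sigma$. Let $\tau$ be the union of their cores. Call a radius $\rho$ \emph{admissible} if it is one of the $R_k$ or if, in the finite case, $\rho\geq R_n$. The next proof is a product disc decomposition in the sense of Gabai \cite{Ga}.

\begin{lem}\label{inj}
For admissible $\rho$, every component of $\Sigma\cap B_\rho$ is $\pi_1$-injective in $B_\rho\setminus\tau$.
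\end{lem}

\begin{proof}
The claim is vacuous for $\rho=R_0$, and in the finite case nothing changes beyond $R_n$. Assume it for $R_j$, and let $Y=B_{R_{j+1}}\setminus\tau$. For each tube of step $j$, with neck $N_P$, consider the disc $D=(\beta^0\times[|P|,R_{j+1}])\setminus\tau$ above its core. It is properly embedded in $Y$, is simply connected, and meets $\Sigma$ in exactly one arc.

Cutting $Y$ along these discs gives a space $Y'$ which deformation retracts radially onto $B_{R_j}\setminus\tau$. The cut surface consists of $\Sigma\cap B_{R_j}$ with a collar attached, together with some discs. By induction its components are $\pi_1$-injective in $Y'$.

The universal cover of $Y$ is a tree of copies of the universal cover of $Y'$, glued along lifts of the discs $D$. The preimage of $\Sigma$ therefore consists of simply connected pieces glued along arcs. Each lifted disc separates the cover and contains only one of these arcs. So the pieces are glued in the pattern of a forest, and every component of the preimage is simply connected.
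\end{proof}

For admissible $\rho$, apply Theorem \ref{plateau} to $\Sigma\cap B_\rho$ in the complement of the tubes. We obtain a stable expander $E^\rho$ in $B_\rho$ which has the same boundary and misses the interiors of the tubes. The isotopy takes place in the complement of $\tau$, so the components of $E^\rho$ are $\pi_1$-injective in $B_\rho\setminus\tau$.

\subsection*{The solutions in a shell} Suppose a surface is $\eta_j$-conical over $\Gamma_j$ at radius $R_j$. By scaling down its graph function $u$ with a fixed cutoff in $r$, we can isotope it within $S^2\times(R_j/2,2R_j)$ to agree with $C(\Gamma_j)$ near $\partial B_{R_j}$. We call this \emph{straightening}. Put $A_j=S^2\times[R_j,R_{j+1}]$.

\begin{lem}\label{shell}
Suppose $E=E^\rho$ is $\eta_i$-conical over $\Gamma_i$ at radius $R_i$ for $i=j$ and $i=j+1$. Then, after straightening, $E\cap A_j$ is isotopic in $A_j$, rel boundary, to $\Sigma\cap A_j$.
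\end{lem}

\begin{proof}
By choices (3) and (5), applied to $E\cap B_{R_{j+1}}$, the surface $E\cap A_j$ lies in $\Int U_j\times[R_j,R_{j+1}]$.

Let $\beta$ be a cross-cut and put $\Delta=\beta\times[R_j,R_{j+1}]$. We claim that $E$ meets $\Delta$ transversally in a single arc. By (2) and (5), $E$ meets $\partial\Delta$ in exactly two points, both on the outer sphere, and crosses $\partial\Delta$ transversally there. The disc $\Delta$ lies in a plane through the origin, which is an expander. No component of $E$ lies in this plane, since it would then contain all of $\Delta$. By the local structure of intersections of minimal surfaces, $E\cap\Delta$ is a finite graph. It has exactly two vertices of valence one, and its other vertices are the tangencies, which have valence at least four.

Suppose this graph contains a simple cycle. The set $\Delta\setminus\tau$ has two components, both simply connected, so the cycle is null-homotopic in $B_\rho\setminus\tau$. By $\pi_1$-injectivity it bounds a disc in $E$. The boundary of this disc lies in the plane of $\Delta$, so the disc does too. By unique continuation so does a component of $E$, which we have excluded. Hence the graph is a forest with exactly two leaves, that is, a single arc without tangencies. This proves the claim.

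Now cut $U_j\times[R_j,R_{j+1}]$ along the discs $\Delta$. Each resulting piece $V$ is a ball or a solid torus, and its interior misses $\tau$. Put $F=E\cap V$. If $V$ is a ball, then $\partial F$ is one circle. If $V$ is a solid torus, then $\partial F$ consists of two circles, each generating $\pi_1(V)$.

The surface $F$ has no closed components, and we claim it has genus zero. Otherwise it contains two simple closed curves crossing exactly once. Since $\pi_1(V)$ is abelian, their commutator is trivial in $B_\rho\setminus\tau$, and hence in $E$. Commuting elements of the free fundamental group of a component of $E$ are powers of a common element. The two curves then have algebraic intersection number zero, a contradiction. So $F$ is a disc when $V$ is a ball. When $V$ is a solid torus, neither boundary circle bounds a disc in $V$, so $F$ is an annulus.

The surface $\Sigma\cap V$ is likewise a disc or an annulus. Straightening preserves the pieces $V$, because $\Gamma_{j+1}$ crosses each $\beta$ perpendicularly. After straightening, we isotope the arc $E\cap\Delta$ to $\Sigma\cap\Delta$ within each disc $\Delta$. Then $F$ and $\Sigma\cap V$ have the same boundary. Two discs in a ball with the same boundary are isotopic rel boundary. So are two annuli in a solid torus with the same longitudinal boundary, since each is parallel to both of the annuli into which that boundary divides the torus. The lemma follows.
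\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
Suppose first that $S$ has infinitely many critical points, and let $E_k=E^{R_k}$. Its boundary is $R_k\Gamma_k$, so by (5) it is $\eta_{k-1}$-conical over $\Gamma_{k-1}$ at radius $R_{k-1}$. We may then apply Corollary \ref{bridge} to $E_k\cap B_{R_{k-1}}$, and so on. By downward induction,
\begin{equation}\label{control}
E_k\text{ is $\eta_j$-conical over $\Gamma_j$ at radius $R_j$ for all }j<k .
\end{equation}
In particular $E_k\cap B_{R_0}=\emptyset$, since $\Gamma_0=\emptyset$ and there are no closed expanders.

By \eqref{control} and Lemma \ref{mono}, the area of $E_k\cap B_{R_j}$ is bounded independently of $k$. By stability, a subsequence converges smoothly to a properly embedded stable expander $M$, which also satisfies \eqref{control} for all $j$. Each component of $M$ is noncompact, so it crosses a shell in which the $E_k$ are single graphs. The multiplicity is therefore one.

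Straighten $M$ and the $E_k$ at the radii $R_j$. For fixed $j$ and large $k$ in the subsequence, $M\cap A_j$ is a small perturbation of $E_k\cap A_j$ with the same boundary. By Lemma \ref{shell} it is isotopic rel boundary to $\Sigma\cap A_j$. These isotopies are supported in the separate shells $A_j$, so together they form an ambient isotopy of $\R^3$ from $M$ to $\Sigma$.

Now suppose $S$ has $n$ critical points. Apply Proposition \ref{compact}, with $\Gamma=\Gamma_n$ and $\alpha=\emptyset$, to the surfaces $E^\rho$ as $\rho\to\infty$. A subsequence converges with multiplicity one to a stable expander $M$ smoothly asymptotic to $C(\Gamma_n)$. This $M$ is $\frac{\eta_n}2$-conical on $[R_n/3,\infty)$. So for large $\rho$ in the subsequence, $E^\rho$ is $\eta_n$-conical at radius $R_n$. As before, \eqref{control} follows for all $j\leq n$, and Lemma \ref{shell} identifies $M$ with $\Sigma$ inside $B_{R_n}$. Outside $B_{R_n}$, the surface $M$ is a graph over $\Sigma$. So $M$ is isotopic to $\Sigma$.
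\end{proof}

In the finite case the proof also shows that $(B_R,M\cap B_R)$ is orientation preservingly diffeomorphic to $(B_r,S\cap B_r)$ for all large $R$ and $r$.

\section{Knottedness of expanders with few ends}

Any sequence of moves, starting from the empty link, traces out a ribbon surface: tilting each piece $Q^\eps\times\{s\}$ turns it into one minimum or one saddle of $|X|^2$. By Theorem \ref{main}, to construct a stable expander we only need to list moves.

\begin{proof}[Proof of Corollary \ref{all}]
By \cite{FMM} (see also \cite[Section 2.1]{MaW}), an open, connected, orientable surface has a compact exhaustion of the following kind. It begins with a disc. At each stage, apart from collars, at most one pair of pants or one annulus with a handle is attached along a single boundary circle.

The disc is traced by a birth. A pair of pants is traced by a band move along a short arc with both ends on the given circle, which splits that circle in two. An annulus with a handle is traced by the same move, followed by a band move rejoining the two circles. The resulting ribbon surface is diffeomorphic to the given one.
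\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(2)]
Let $b=b(K)$. Write $K$ as the union of a trivial tangle $t_1,\dots,t_b$ in a ball $B$ and disjoint arcs $a_1,\dots,a_b\subset\partial B$. The $t_i$ are simultaneously parallel to disjoint arcs in $\partial B$. For each $i$, perform a birth of a circle around the arc parallel to $t_i$, and then a band move across the disc bounded by this circle. This traces the boundaries of tubular neighborhoods of the $t_i$.

Next perform band moves along $a_1,\dots,a_b$. The surface now bounds a regular neighborhood $I$ of $K$ in $B$, which meets $\partial B$ in $b$ discs. A band move across one of these discs splits it in two and does not change the isotopy class of $I$ in $\R^3$. So we obtain finitely ribbon $K$-tori with any number $r\geq b$ of ends, and Theorem \ref{main} realizes them as stable expanders.

For the converse we may assume that $K$ is nontrivial. The argument is in the spirit of Kuiper and Meeks \cite{KM}, who relate critical points on a knotted torus to the bridge number of its core. Let the expander $M$ be a $K$-torus with $r$ ends. Choose $a$ so that $f_a$ is Morse on $M$ with no local maxima, and let $B$ be a large ball centered at $a$. Then $M\cap B$, together with $r$ discs in $\partial B$, bounds a solid torus $I$ with core $K$.

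Take a gradient-like vector field for $f_a$ on $M\cap B$ with no trajectories joining two saddles. As there are no maxima, the ascending trajectories of each saddle form an arc with both ends on $\partial B$. These arcs are disjoint, and $f_a$ has a single critical point, a minimum, on each. Regard them as the edges of a graph in $\partial I$ whose vertices are the $r$ discs. The complement of the graph consists of the basins of the minima, which are open discs. So the graph carries $H_1(\partial I)$, and some simple cycle in it is nonzero in $H_1(I)\cong\Z$.

This cycle gives a simple closed curve $\gamma\subset\partial I$ made of at most $r$ of the arcs, joined by disjoint arcs in $\partial B$. Hence $b(\gamma)\leq r$. Pushed into $I$, the curve $\gamma$ meets every meridian disc. Schubert's theorem \cite{Schub,Schul} says that a knot which lies in a knotted solid torus with core $K$, and meets every meridian disc at least $k$ times, has bridge number at least $k\,b(K)$. Therefore $b(K)\leq b(\gamma)\leq r$.
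\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(1)]
By \cite[Theorem 1.2]{MW2}, there are no knotted examples when $r=1$ or $(g,r)=(0,2)$.

For the other pairs we use the following invariants. Given a component $O$ of $\R^3\setminus M$ and a set $J$ of ends of $M$, let $G(O,J)$ be the quotient of $\pi_1(O)$ by the loops around the ends in $J$. The finite collection of these groups depends only on the isotopy class of $M$. In our examples the boundary circles will bound disjoint discs, and for the unknotted surface with this boundary pattern all the groups are free.

Let $K_m$, $m\geq1$, be the $(2,2m+1)$ torus knot. It has bridge number two. Its group $\pi_m$ is not cyclic and has nontrivial center, so it is freely indecomposable and not free. The $\pi_m$ are pairwise non-isomorphic. Below, $O$ denotes the side of the surface not containing $I$.

Let $g\geq1$ and $r\geq2$. Start with the $K_m$-torus with $r$ ends constructed above. Split one disc of $I\cap\partial B$ by a band move, and rejoin the halves by a second band crossing the first. This adds a trivial handle to $I$. Doing so $g-1$ times gives a finitely ribbon surface of genus $g$ with $r$ ends. If $J$ is the set of all ends, van Kampen's theorem gives
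\[
G(O,J)=\pi_1(\R^3\setminus I)=\pi_m*F_{g-1},
\]
where $F_{g-1}$ is free of rank $g-1$.

Let $g=0$ and $r\geq3$. Follow the construction for $K_m$, but omit the band move along $a_2$. The surface is then a pair of pants, with one end at $a_1$ and one at each endpoint of $a_2$. Split the disc at $a_1$ into $r-2$ discs, and let $J$ be the set of the corresponding ends. Then $G(O,J)$ is the group of the complement in $B$ of the arc $t_1\cup a_1\cup t_2$, with its interior pushed into $B$. This group is $\pi_m$.

In both cases the group is not free, so the stable expander given by Theorem \ref{main} is knotted. By the uniqueness of free product decompositions, the groups are pairwise non-isomorphic as $m$ varies. Each surface has only finitely many groups $G(O,J)$, so infinitely many isotopy classes occur.
\end{proof}

\begin{rem}
It is shown in \cite{MW2} that a connected asymptotically conical expander divides each large ball into two handlebodies. This condition is strictly weaker than being finitely ribbon. The $(3,4)$ torus knot $K$ has an unknotting tunnel $t$, so the boundary of a regular neighborhood of $K\cup t$ is a Heegaard surface of $S^3$. Remove from $S^3$ a small ball around a cross-section of the tunnel. What remains is a $K$-torus with two boundary circles which divides a ball into two handlebodies. Since $b(K)=3$, Theorem \ref{sharp}(2) shows that no asymptotically conical expander has this form in large balls.
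\end{rem}

\end{document}
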